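\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\tilde{\mathfrak n}_-}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tor}{Tor}

\title[Bases and classical freeness in type $A$]{Bases of all standard $\mathfrak{sl}(3,\C)^{\sim}$-modules\\ and classical freeness in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Meurman and Primc constructed a monomial basis of the basic $A_2^{(1)}$-module described by difference conditions. We construct such a basis for every standard $A_2^{(1)}$-module, of any level, and obtain a Rogers--Ramanujan type identity for each highest weight. In arbitrary rank we determine the defining relations of the associated graded of the vacuum $A_{n-1}^{(1)}$-module. This shows that the vertex operator algebra $L_k(\mathfrak{sl}_n)$ is classically free for all $n\ge2$ and all integers $k\ge1$, extending Kanade's theorem for $k=1$.
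\end{abstract}

\maketitle

\section*{Introduction}

In the work of J.~Lepowsky and R.~L.~Wilson \cite{LW} the difference conditions of the Rogers--Ramanujan identities describe a basis: vertex operator relations remove certain monomials from a spanning set, and the remaining monomials are linearly independent. For Poincar\'e--Birkhoff--Witt (PBW) spanning sets of standard modules of level $k$, the relevant relations are $x_\theta(z)^{k+1}=0$ and its conjugates. A.~Meurman and M.~Primc used them in \cite{MP1} to construct bases of all standard $A_1^{(1)}$-modules; see also \cite{FKLMM}. In \cite{MP2} they treated the basic $A_2^{(1)}$-module, where two families of cubic monomials must be removed in addition to the quadratic ones, and they left open what happens at higher levels and ranks.

At level one the higher ranks are now understood. J.~Dousse and I.~Konan \cite{DK} extended the partition identity of \cite{MP2} to $A_{n-1}^{(1)}$. S.~Kanade \cite{Kan} used their result to obtain a monomial basis of the basic module and to prove that $L_1(\mathfrak{sl}_n)$ is classically free. For vacuum modules of type $C_n^{(1)}$, bases \cite{PS,PT} and classical freeness \cite{LS} are known at every level; for classical freeness of $L_k(\mathfrak{sl}_2)$ see \cite{EH}. Classical freeness had been expected for all simple Lie algebras (cf.\ \cite{F}), but it fails for $E_8$ at level one \cite{SZ}. In type $A_{n-1}^{(1)}$ with $n\ge3$ and $k\ge2$ there are partition models for the characters (see \cite{G}), but to our knowledge neither PBW bases with difference conditions nor classical freeness were known. In this paper we obtain the bases for $n=3$, and classical freeness for all $n$.

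Let $\g=\mathfrak{sl}(3,\C)$, with Cartan subalgebra $\h$. We keep the notation of \cite{MP2}:
\begin{gather*}
X_1=[e_1,e_2],\quad X_2=e_1,\quad X_3=e_2,\quad X_4=h_1,\\
X_5=h_2,\quad X_6=f_2,\quad X_7=f_1,\quad X_8=[f_2,f_1].
\end{gather*}
For $m\ge0$ the $m$-th \emph{block} consists of the six elements
\begin{align*}
A_{0,m}&=X_1(-m-1),& A_{1,m}&=X_7(-m),& A_{2,m}&=X_6(-m),\\
B_{0,m}&=X_8(-m),& B_{1,m}&=X_2(-m-1),& B_{2,m}&=X_3(-m-1)
\end{align*}
of the affine Lie algebra $\tilde\g$. The first index is read modulo $3$. The blocks, together with $h_1(-m)$ and $h_2(-m)$ for $m\ge1$, form a basis of $\n$. The principal degrees of $h_i(-m)$, $A_{i,m}$, $B_{i,m}$ are $3m$, $3m+1$, $3m+2$.

Fix $\Lambda=k_0\Lambda_0+k_1\Lambda_1+k_2\Lambda_2$, dominant integral of level $k\ge1$. Let $\pi$ be a monomial in which $A_{i,m}$, $B_{i,m}$, $h_i(-m)$ have exponents $a_{i,m}$, $b_{i,m}$, $c_{i,m}$. Write $x_+=\max(x,0)$ and set
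\[
r_m=\Bigl(\sum_i(a_{i,m}+b_{i,m})-k\Bigr)_+,
\]
\begin{align*}
\ell^+_{i,m}&=a_{i,m}+\delta_{i0}\,r_m,& u^+_{i,m}&=a_{i+1,m}+a_{i+2,m}+b_{i,m},\\
\ell^-_{i,m+1}&=b_{i,m}+\delta_{i0}\,r_m,& u^-_{i,m+1}&=b_{i+1,m}+b_{i+2,m}+a_{i,m}.
\end{align*}
When $m\ge1$ is fixed we drop it from the notation and put
\[
\ell_i=\max(\ell_i^+,\ell_i^-),\qquad u_i=\max(u_i^+,u_i^-),\qquad d_i=k-\ell_i-u_i.
\]
We call $\pi$ \emph{admissible} if it satisfies the difference conditions
\begin{equation}\label{D1}
r_m\le\min(a_{1,m},b_{1,m},a_{2,m},b_{2,m})\qquad(m\ge0),
\end{equation}
\begin{equation}\label{D2}
\begin{gathered}
c_1\le d_1,\qquad c_2\le\min(d_0,d_2),\qquad c_1+2c_2\le d_0+d_2,\\
c_1+c_2\le\min\Bigl(k-\sum_i\ell_i,\ 2k-\sum_iu_i\Bigr)\qquad(m\ge1),
\end{gathered}
\end{equation}
and the initial conditions
\begin{equation}\label{IC}
\ell^+_{i,0}\le k_i,\qquad u^+_{i,0}\le k-k_i\qquad(i=0,1,2).
\end{equation}
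When written out, these are upper bounds for linear forms with nonnegative coefficients, each involving at most five consecutive principal degrees. In particular, divisors of admissible monomials are admissible.

\begin{thmA}
The vectors $\pi v_\Lambda$, where $\pi$ is admissible and the factors of each $\pi$ are taken in any chosen order, form a basis of the standard $\mathfrak{sl}(3,\C)^\sim$-module $L(\Lambda)$.
\end{thmA}

For $\Lambda=\Lambda_0$ this is Theorem A of \cite{MP2}. In that case \eqref{D1} allows at most one factor from each block, and the bound $2k-\sum u_i$ is redundant. The conditions exclude the $27+27$ quadratic families of \cite{MP2}, and $c_1+2c_2\le d_0+d_2$ excludes the two cubic families
\[
X_3(j-1)X_4(j)X_1(j),\qquad X_8(j-1)X_4(j-1)X_6(j).
\]
Two phenomena appear only at higher levels. From level $2$ on, the bound $2k-\sum u_i$ is needed. From level $3$ on, a block may contribute more than $k$ factors: for example, $A_{1,0}B_{1,0}A_{2,0}B_{2,0}$ is admissible for $\Lambda_0+\Lambda_1+\Lambda_2$.

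Now let $\g=\mathfrak{sl}(n,\C)$ and $\tilde\g_{<0}=t^{-1}\g[t^{-1}]$. Let $J_k\subset S(\tilde\g_{<0})$ be the ideal generated by the coefficients of the series
\[
\Bigl(\sum_{m\ge0}x(-m-1)z^m\Bigr)^{k+1},\qquad x\in\g\text{ of rank one}.
\]
The quotient $S(\tilde\g_{<0})/J_k$ is the arc algebra of Zhu's $C_2$-algebra of $L_k(\g)=L(k\Lambda_0)$. It maps onto the associated graded $\gr L(k\Lambda_0)$ for the PBW filtration, and $L_k(\g)$ is \emph{classically free} if this map is bijective (cf.\ \cite[Section 2]{Kan}). Let $P'_\mu(x)$ be the Hall--Littlewood function $P_\mu(\,\cdot\,;q)$ evaluated at the alphabet $\{x_iq^m\mid m\ge0\}$, and let $\mu'$ denote the conjugate of a partition $\mu$.

\begin{thmB}
For all $n\ge2$ and $k\ge1$ we have $\gr L(k\Lambda_0)\cong S(\tilde\g_{<0})/J_k$. Moreover, with $x_i=e^{\epsilon_i-\epsilon_n}$ for $1\le i<n$, the character of $L(k\Lambda_0)$ is
\begin{equation}\label{chi}
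\chi_k=\sum_{\mu_1,\nu_1\le k}q^{\frac12\sum_r(\mu'_r-\nu'_r)^2+\frac12(|\mu|+|\nu|)}\,P'_\mu(x)\,P'_\nu(x^{-1}),
\end{equation}
the sum being over pairs of partitions.
\end{thmB}

Theorem A is proved in the next section. We work in the dual space, as in \cite{FS}, and find the difference conditions as limits of the relations. For linear independence we do not construct relations among relations. Instead we compare the number of admissible monomials with the Verlinde dimension of a space of coinvariants, a method introduced for $\mathfrak{sl}(2,\C)$ in \cite{FL,FKLMM}. The proof of Theorem B, in the section after that, rests on S.~Kato's results on modules over $\C[z_1,\dots,z_s]\rtimes\mathfrak S_s$ and on an identity of S.~O.~Warnaar. For $n=2$ formula \eqref{chi} goes back to \cite{FS}, and Hall--Littlewood formulas for some other types are given in \cite{BW}. The last section contains the partition identities (Theorem C).

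\section*{Bases of standard modules}

In this section $\g=\mathfrak{sl}(3,\C)$. The PBW filtration gives $\gr L(\Lambda)=S(\n)/I$ for an ideal $I$. Let $x_{i,m}$, $y_{i,m}$, $\tau_{i,m}$ be the coordinates dual to $A_{i,m}$, $B_{i,m}$, $h_i(-m)$. Elements of $\n$, and infinite linear combinations of them, act as derivations on polynomials in these coordinates. The graded dual of $\gr L(\Lambda)$ is the space $\V$ of polynomials killed by $I$.

For a subspace $U\subset\n$ let $\deg_U\varphi$ be the degree of $\varphi$ along $U$, that is, the least $d$ with $S^{d+1}(U)\varphi=0$. It is additive on products. We have $\deg_U\varphi\le d$ as soon as $\xi^{d+1}\varphi=0$ for a Zariski dense set of $\xi\in U$.

We write elements of the completion of $\n$ as arrays $(w_{ij})_{j>i}$ with $w_{i+3,j+3}=w_{ij}$. For $1\le i,j\le3$ the entry $w_{i,j+3m}$ is the coefficient of $E_{ji}\otimes t^{-m}$. Thus $A_{i,m}$ is in position $(i,i+1+3m)$ and $B_{i,m}$ is in position $(i+1,i+3+3m)$. We put $h_0=-h_1-h_2$.

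\begin{lemma}\label{null}
Let $p,p^*$ be $3$-periodic sequences with $\sum_{i=1}^3p_ip_i^*=0$, and let $z\ne0$. Then the array $\xi=(p_ip^*_jz^{j-i})$ satisfies $\xi^{k+1}\V=0$.
\end{lemma}

\begin{proof}
The matrix $x=\sum_{i,j=1}^3p_ip_j^*z^{j-i}E_{ji}$ is zero or conjugate to a highest root vector. Hence the $x(m)$ commute and $(\sum_mx(-m)\zeta^m)^{k+1}=0$ on $L(\Lambda)$ (cf.\ \cite{LP}). Apply this to $v_\Lambda$. The Borel subalgebra preserves the PBW filtration, so only the components in $\n$ contribute in $\gr L(\Lambda)$. Now put $\zeta=z^3$.
\end{proof}

Fix $0\ne\varphi\in\V$. Give a coordinate of principal degree $d$ the \emph{cost} $d^2$, and let $\varphi^0$ be the component of $\varphi$ of highest cost $\omega$. Then
\[
\varphi^\e(w)=\e^{\omega}\varphi\bigl(\e^{-(j-i)^2}w_{ij}\bigr)\longrightarrow\varphi^0\qquad(\e\to0^+).
\]
When $m$ is fixed we subtract $3m$ from all column indices, so that principal degree $3m$ lies on the diagonal. By Lemma \ref{null}, after rescaling $p$ and $z$, we have $\xi^{k+1}\varphi^\e=0$ for every array
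\begin{equation}\label{enull}
\xi=\bigl(p_ip_j^*z^{d}\e^{d^2}\bigr),\qquad d=j-i,\quad\sum p_ip_i^*=0.
\end{equation}
Entries with $d\le-3m$ are ignored. If such arrays converge entrywise to $\xi$ as $\e\to0$, then $\xi^{k+1}\varphi^0=0$. Set
\begin{align*}
Z_i^+&=A_{i,m},&T_i^+&=\{A_{i+1,m},A_{i+2,m},B_{i,m}\},\\
Z_i^-&=B_{i,m-1},&T_i^-&=\{B_{i+1,m-1},B_{i+2,m-1},A_{i,m-1}\}.
\end{align*}
Transposition of arrays exchanges the two signs.

\begin{lemma}\label{paths}
Let $m\ge1$. For all independent choices of signs, $\deg_U\varphi^0\le k$ for
\[
U=\langle Z_i^\pm,T_i^\pm,h_i(-m)\rangle\quad\text{and}\quad U=\langle Z_0^\pm,Z_1^\pm,Z_2^\pm,\h(-m)\rangle.
\]
\end{lemma}

\begin{proof}
With steps $(1,0)$ and $(0,1)$, the position of $Z_i^\pm$ joins $(i,i)$ to $(i+1,i+1)$, and the positions of $T_i^\pm$ join $(i+1,i+1)$ to $(i+3,i+3)$. So $U$ is the space of traceless arrays supported on a periodic lattice path $\gamma$ which meets the diagonal at least twice per period.

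Every periodic function on a periodic path, with values in a divisible abelian group, has the form
\begin{equation}\label{pot}
\alpha_i+\beta_j+(j-i)\zeta,\qquad\alpha,\beta\text{ periodic}.
\end{equation}
Indeed, each step enters a new row or column. So the function is the sum of a function of $i$ and a function of $j$, and these are unique up to a constant. By periodicity they change by opposite constants over a period.

Choose real $\alpha,\beta,\zeta$ so that $e(i,j)=\alpha_i+\beta_j+d\zeta+d^2$ vanishes on $\gamma$. We have
\[
e(i,j+1)+e(i+1,j)-e(i,j)-e(i+1,j+1)=2.
\]
Summing over the unit squares between a point and $\gamma$ shows that $e>0$ off $\gamma$.

The arrays $\xi\in U$ with no zero entry on $\gamma$ are dense in $U$. By \eqref{pot} for the group $\C^\times$, such an array equals $p_ip_j^*z^d$ on $\gamma$. Substitute $p_i\e^{\alpha_i}$, $p_j^*\e^{\beta_j}$, $z\e^\zeta$ in \eqref{enull}. The resulting arrays converge to $\xi$, and $\sum p_ip_i^*\e^{e(i,i)}$ tends to the trace of $\xi$, which is $0$. We make this sum exactly zero by multiplying one $p_i$ with $(i,i)\in\gamma$ by a factor tending to $1$. Hence $\xi^{k+1}\varphi^0=0$.
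\end{proof}

The path which stays inside a block behaves differently. Put
\[
Q_m=\sum_ix_{i,m}\,y_{i,m}\,x_{i+1,m}\,y_{i+1,m}.
\]
This quartic is irreducible, being linear in $x_{0,m}$ with coprime coefficients. By the \emph{multidegree} of a monomial we mean the list of its degrees in each block and in each $\h(-m)$.

\begin{lemma}\label{quartic}
A multihomogeneous component $\psi$ of $\varphi^0$ of degree $k+r$ in the $m$-th block, $r>0$, is divisible by $Q_m^r$.
\end{lemma}

\begin{proof}
In \eqref{enull} replace $z$ by $z\e^{-3}$ and multiply by $\e^2$. The exponent of $\e$ becomes $(d-1)(d-2)$. So the limit lies in the $m$-th block and has coordinates $x_i=p_ip^*_{i+1}z$ and $y_i=p_{i+1}p_i^*z^2$. By \eqref{pot}, every point of the block with nonzero coordinates has this form for some $p,p^*,z$, and there
\[
Q_m=z^6\prod_ip_ip_i^*\cdot\sum_ip_ip_i^*.
\]
Hence $\xi^{k+1}\psi=0$ for all $\xi$ in the hypersurface $Q_m=0$. For a form of degree $k+r$ this means vanishing to order $r$ at $\xi$.
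\end{proof}

The next bound comes from two arrays \eqref{enull} with the same limit.

\begin{lemma}\label{secant}
Let $m\ge1$. If the three signs are not all equal, the exponents of every monomial of $\varphi^0$ satisfy
\[
c_1+c_2+u_0^\pm+u_1^\pm+u_2^\pm\le2k.
\]
\end{lemma}

\begin{proof}
The family \eqref{enull} is invariant under transposition and under $(i,j)\mapsto(i+1,j+1)$. So we may take the signs $+,+,-$. Put $A=A_{2,m}$ and
\[
U=\langle A_{0,m},A_{1,m},B_{0,m},B_{1,m},T_2^-,\h(-m)\rangle.
\]
We must show that $A^a\eta^b\varphi^0=0$ for $\eta\in U$ and $2a+b>2k$.

First use in \eqref{enull} the parameters
\[
(p_1\e^{2/3},\,1,\,p_3\e^{4/3}),\qquad(p_1^*\e^{2/3},\,p_2^*\e^{4/3},\,1),\qquad z\e^{-5/3},
\]
with $p_1p_1^*+p_2^*+p_3=0$, and divide by the entry $(2,3)$. We get $\xi'=A+\e^2\eta'+o(\e^2)$, where the only entries of $\eta'$ are
\begin{gather*}
x_0=p_3p_1^*,\quad x_1=p_1p_2^*,\quad y_0=p_1z,\quad y_1=p_1^*z\quad\text{in the $m$-th block},\\
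(w_{11},w_{22},w_{33})=(p_1p_1^*,\,p_2^*,\,p_3)/z.
\end{gather*}
Here $w_{11}=-x_1/y_0-x_0/y_1$. The four numbers $x_0,x_1,y_0,y_1$ can be prescribed generically, by taking $z^3=y_0y_1/w_{11}$.

Next use, with new constants, the parameters
\[
(p_1\e^{8/3},\,1,\,p_3\e^{10/3}),\qquad(p_1^*\e^{8/3},\,p_2^*\e^{10/3},\,1),\qquad z\e^{1/3},
\]
with $p_3=-p_2^*-\e^2p_1p_1^*$. In the same way we get $\xi''=A+\e^2\eta''+o(\e^2)$, where
\[
\eta''=p_1z^{-2}B_{0,m-1}+p_1^*z^{-2}B_{1,m-1}+z^{-3}A_{2,m-1}+p_2^*z^{-1}h_2(-m)
\]
is a generic element of $\langle T_2^-,h_2(-m)\rangle$. The quotient of $U$ by this subspace has coordinates $x_0,x_1,y_0,y_1,w_{11}$. In it, $\eta'$ is a generic point of the graph of a nonzero function homogeneous of degree $0$. Hence the scalar multiples of the vectors $\eta=\eta'-\eta''$ are dense in $U$.

Let $2a+b>2k$ and $\sigma=a+b$, so that $\sigma>k$. The degree $\sigma$ part of $\C[X,Y]/(X^{k+1},(X+Y)^{k+1})$ is spanned by the monomials $X^{a'}Y^{\sigma-a'}$ with $a'<a$. Indeed, a form of degree $\sigma$ in dual variables $s,s'$, orthogonal to these monomials and to the ideal, is divisible by $s^a(s')^{\sigma-k}(s-s')^{\sigma-k}$, whose degree exceeds $\sigma$.

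Take $X=\xi''$ and $Y=\xi'-\xi''=\e^2(\eta+o(1))$. Then $X^aY^b\varphi^\e$ is a fixed linear combination of the $X^{a'}Y^{\sigma-a'}\varphi^\e$ with $a'<a$, so it is $O(\e^{2b+2})$. Dividing by $\e^{2b}$ and letting $\e\to0$ gives $A^a\eta^b\varphi^0=0$.
\end{proof}

The initial conditions come from the inequalities of \cite{FFL} for three copies of $\mathfrak{sl}(3,\C)$.

\begin{lemma}\label{initial}
For $m=0$ we have $\deg_{\langle Z_i^+\rangle}\varphi^0\le k_i$ and $\deg_{\langle T_i^+\rangle}\varphi^0\le k-k_i$.
\end{lemma}

\begin{proof}
These are conditions on each monomial, so it suffices to prove them for $\varphi$. The $A_{i,0}$ are the Chevalley generators $f_i$ of $\tilde\g$, and $f_i^{k_i+1}v_\Lambda=0$. The Chevalley generators with indices different from $i$ generate a copy of $\mathfrak{sl}(3,\C)$ with lowest root vector $B_{i,0}$, and $B_{i,0}^{k-k_i+1}v_\Lambda=0$. Its positive unipotent subgroup fixes $v_\Lambda$. Modulo the Borel subalgebra, this subgroup moves $B_{i,0}$ to $B_{i,0}+\alpha A_{i+1,0}+\beta A_{i+2,0}$ with arbitrary $\alpha,\beta$.
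\end{proof}

\begin{proposition}\label{span}
The admissible monomials span $\gr L(\Lambda)$.
\end{proposition}

\begin{proof}
It suffices to show that every nonzero $\varphi\in\V$ contains a monomial with admissible exponents. Let $\psi\neq0$ be a multihomogeneous component of $\varphi^0$. The bounds of Lemmas \ref{paths} and \ref{initial} hold for $\psi$. Choose a lexicographic order in which all $x$'s and $y$'s are greater than all $\tau$'s, the variables $x_{1,m},x_{2,m}$ are the greatest in their block, and $\tau_{1,m}>\tau_{2,m}$. We show that the leading monomial $\pi$ of $\psi$ is admissible.

By Lemma \ref{quartic}, $\psi=\psi'\prod Q_m^{r_m}$. The leading monomial of $Q_m$ is $x_{1,m}y_{1,m}x_{2,m}y_{2,m}$, which gives \eqref{D1}. Regard $\psi'$ as a polynomial in the $x$'s and $y$'s, and let $Mg$ be its leading term. Here $M$ is a monomial and $g$ is a polynomial in the $\tau$'s. Put $F=M\prod Q_m^{r_m}$. Each subspace $U$ in Lemmas \ref{paths} and \ref{initial} is spanned by block elements and elements of some $\h(-m)$. Hence $\deg_U(Mg)\le\deg_U\psi'$, and
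\begin{equation}\label{add}
\deg_UF+\deg_Ug\le\deg_U\psi.
\end{equation}

The degree of $Q_m$ is $1$ along $Z_i^+$, it is $2$ along $T_i^+$, and it is $3$ along both together. Along two or three of the $Z_i^+$ it is $2$. The same holds for $Q_{m-1}$ with the sign $-$. Therefore $F$ has degree $\ell_i^\pm$ along $Z_i^\pm$, degree $u_i^\pm$ along $T_i^\pm$, and degree $\ell_i^\pm+u_i^\pm$ along both. Along $Z_0^\pm,Z_1^\pm,Z_2^\pm$ it has degree $\sum\ell_i^\pm$, unless all three lie in one block with $r>0$. In particular, Lemma \ref{initial} gives \eqref{IC}.

Fix $m\ge1$. The polynomial $g$ is homogeneous of degree $\sigma=c_1+c_2$ in $\tau_1,\tau_2$. By \eqref{add} and Lemma \ref{paths}, its degree along $h_i(-m)$ is at most $d_i$. So $g$ is divisible by
\[
\tau_2^{(\sigma-d_1)_+}\,\tau_1^{(\sigma-d_2)_+}\,(\tau_1-\tau_2)^{(\sigma-d_0)_+}.
\]
Taking leading monomials, we get
\begin{equation}\label{cc}
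c_2\ge(\sigma-d_1)_+,\qquad c_1\ge(\sigma-d_0)_++(\sigma-d_2)_+.
\end{equation}
These inequalities are equivalent to the first line of \eqref{D2}, and they imply $2\sigma\le\sum d_i$.

It remains to prove $\sigma\le k-\sum\ell_i^\pm$ and $\sigma\le2k-\sum u_i^\pm$. For mixed signs these follow from Lemmas \ref{paths} and \ref{secant}. Let all signs be $+$; the other case is the same. We have $\sum u_i^+\le k+\sum\ell_i^+$, with equality if $r_m>0$. So the first bound implies the second. If $r_m=0$, the first bound follows from Lemma \ref{paths}. If $r_m>0$, it follows from
\[
2\sigma\le\sum d_i\le3k-\sum\ell_i^+-\sum u_i^+=2\Bigl(k-\sum\ell_i^+\Bigr).\qedhere
\]
\end{proof}

We now count admissible monomials. Let $P_k$ be the set of dominant integral weights $\lambda=(\lambda_0,\lambda_1,\lambda_2)$ of level $k$, and let $V_\lambda$ be the corresponding irreducible $\g$-modules.

\begin{lemma}\label{cartan}
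Fix $m\ge1$ and the exponents in all blocks. The number of solutions $(c_1,c_2)$ of \eqref{D2} equals the number of $\lambda\in P_k$ with $\ell_i\le\lambda_i\le k-u_i$ for all $i$.
\end{lemma}

\begin{proof}
Both numbers vanish if some $d_i<0$. Otherwise let $N(\sigma)$ be the coefficient of $q^\sigma$ in $\prod_i(1+q+\dots+q^{d_i})$. This sequence is symmetric and unimodal. Put $d=k-\sum\ell_i$ and $\bar d=2k-\sum u_i$. Then $d+\bar d=\sum d_i$, and the number of weights $\lambda$ is $N(d)=N(\bar d)$.

Let $0\le\sigma\le\min(d,\bar d)$. By \eqref{cc}, the number of solutions with $c_1+c_2=\sigma$ is $D_+$, where $D=\sigma+1-\sum(\sigma-d_i)_+$. On the other hand,
\[
0\le N(\sigma)-N(\sigma-1)=D+\sum_{i<j}(\sigma-d_i-d_j-1)_+.
\]
If the last sum vanishes, this difference is $D_+$. If $\sigma>d_i+d_j+1$ for some pair, then the third of the numbers $d_0,d_1,d_2$ exceeds $\sigma$, and both the difference and $D_+$ are zero. Now sum over $\sigma$.
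\end{proof}

For $\lambda,\mu\in P_k$ let $T(\lambda,\mu)$ be the number of exponent vectors $(a,b)$ of a single block which satisfy \eqref{D1} and, for all $i$,
\begin{equation}\label{block}
\begin{aligned}
a_i+\delta_{i0}r&\le\lambda_i,\qquad&a_{i+1}+a_{i+2}+b_i&\le k-\lambda_i,\\
b_i+\delta_{i0}r&\le\mu_i,&b_{i+1}+b_{i+2}+a_i&\le k-\mu_i.
\end{aligned}
\end{equation}
Let $N_{\lambda\nu}^\mu$ denote the fusion coefficients of level $k$.

\begin{proposition}\label{fusion}
$T(\lambda,\mu)\le\sum_{\nu\in P_k}N_{\lambda\nu}^\mu\dim V_\nu$.
\end{proposition}

\begin{proof}
By \cite{FF}, $N_{\lambda\nu}^\mu$ is the dimension of the space of $v\in V_\nu$ of weight $\mu-\lambda$ killed by $E_{12}^{\lambda_1+1}$, $E_{23}^{\lambda_2+1}$ and $E_{13}^{\mu_0+1}$. By $\mathfrak{sl}(2,\C)$ theory the last condition is equivalent to $E_{31}^{\lambda_0+1}v=0$. Let $F(\lambda,\mu)\subset\C[SL_3]$ be spanned by the matrix coefficients $g\mapsto\langle v^*,gv\rangle$ for all such $v$ and all $\nu\in P_k$. Its dimension is the sum in the statement. We have
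\[
F(\lambda,\mu)F(\lambda',\mu')\subset F(\lambda+\lambda',\mu+\mu'),
\]
by the Leibniz rule and because the highest weights of $V_\nu\otimes V_{\nu'}$ lie in $P_{k+k'}$.

Substitute $g=\exp Y$, where $Y_{ii}=0$, $Y_{i,i+1}=x_i$, $Y_{i+1,i}=y_i$, and take the term of lowest degree of each function. The space $F(\Lambda_i,\Lambda_i)$ contains $1$. The space $F(\Lambda_i,\Lambda_{i+1})$ contains the entries of column $i+1$ of $g$, and $F(\Lambda_i,\Lambda_{i-1})$ contains the entries of row $i$ of $g^{-1}$. So $1$ is a lowest term in every $F(\Lambda_i,\Lambda_j)$, and so are $x_i$ and $y_j$ if $i\ne j$. Moreover,
\[
(g^{\pm1})_{i,i+1}=\pm x_i+\tfrac12y_{i+1}y_{i+2}+\cdots.
\]
Therefore, with $\rho=(1,1,1)$, the function $\prod_ig_{i,i+1}+\prod_i(g^{-1})_{i,i+1}$ lies in $F(\rho,\rho)$ and has lowest term $Q=\sum x_iy_ix_{i+1}y_{i+1}$.

Let $(a,b)$ be counted by $T(\lambda,\mu)$. Subtract $r$ from $a_1,b_1,a_2,b_2$ to get $(a',b')$, and put $k'=k-3r$, $\lambda'=\lambda-r\rho$, $\mu'=\mu-r\rho$. Then $x^{a'}y^{b'}$ has degree at most $k'$, and \eqref{block} holds for the primed data with $r=0$. Write $x^{a'}y^{b'}$ as a product of $k'$ factors $x_i$, $y_i$, $1$.

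We give each factor a first label, using the label $i$ exactly $\lambda'_i$ times, so that each $x_i$ gets the label $i$ and no $y_i$ does. This is possible because the first line of \eqref{block} is Hall's marriage condition for such a labelling. Likewise we give second labels, with multiplicities $\mu'_j$, so that each $y_j$ gets the label $j$ and no $x_j$ does. A factor with labels $i,j$ is a lowest term in $F(\Lambda_i,\Lambda_j)$. Hence $Q^rx^{a'}y^{b'}$ is a lowest term in $F(\lambda,\mu)$. These $T(\lambda,\mu)$ polynomials are linearly independent, since the degree determines $r$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{span} the vectors $\pi v_\Lambda$ span $L=L(\Lambda)$. Fix $N\ge1$. The ideal $t^{-N}\n$ of $\n$ is spanned by the basis elements of principal degree greater than $3N$. So $L/(t^{-N}\n)L$ is spanned by the set $\mathcal B_N$ of those $\pi v_\Lambda$ whose factors have principal degree at most $3N$. By Lemma \ref{cartan}, with $\lambda^0=\Lambda$, the number of these monomials is
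\begin{equation}\label{count}
\sum_{\lambda^1,\dots,\lambda^N\in P_k}\ \prod_{m=1}^NT(\lambda^{m-1},\lambda^m).
\end{equation}

Choose distinct numbers $s_0=0,s_1,\dots,s_N$ and put $f=\prod_{m=1}^N(t^{-1}-s_m)$. Its leading term in $t^{-1}$ is $t^{-N}$. By induction on the degree, $\mathcal B_N$ also spans $L/(f\n)L$.

For $\nu^0,\dots,\nu^N\in P_k$ let $\g[t^{-1}]$ act on $V_{\nu^0}\otimes V_{\nu^1}^*\otimes\dots\otimes V_{\nu^N}^*$ by evaluation at $t^{-1}=s_0,\dots,s_N$. By the Verlinde rule in genus zero \cite{TUY,B}, the space of $\g[t^{-1}]$-homomorphisms from $L$ to this module has dimension
\[
\sum_{\lambda^1,\dots,\lambda^{N-1}}\ \prod_{m=1}^NN_{\lambda^{m-1}\nu^m}^{\lambda^m},\qquad\lambda^N=\nu^0.
\]
These modules are irreducible and pairwise nonisomorphic, so $L$ maps onto their direct sum with these multiplicities. The algebra $f\n$ acts only on the factor $V_{\nu^0}$, through $\mathfrak n_-$, and the coinvariants of that factor are one-dimensional. Hence
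\[
\dim L/(f\n)L\ge\sum_{\lambda^1,\dots,\lambda^N}\ \prod_{m=1}^N\Bigl(\sum_\nu N_{\lambda^{m-1}\nu}^{\lambda^m}\dim V_\nu\Bigr).
\]
By Proposition \ref{fusion} this is at least \eqref{count}. So the vectors of $\mathcal B_N$ are linearly independent for every $N$.
\end{proof}

\section*{Vacuum modules of arbitrary rank}

In this section $\g=\mathfrak{sl}(n,\C)$. We show that $\chi_k$ is an upper bound for the character of $S(\tilde\g_{<0})/J_k$ and a lower bound for that of $L(k\Lambda_0)$. Inequalities between characters are coefficientwise.

The first lemma is a dual form of the known description of Feigin--Stoyanovsky type subspaces \cite{P,T}. We include a short proof. Given a rectangular matrix of variables $y_{ij}(m)$ for each $m\ge0$, the \emph{Hankel matrix} has the entry $y_{ij}(a+b)$ in row $(i,a)$ and column $(j,b)$, where $a,b\ge0$.

\begin{lemma}\label{minors}
A polynomial in the $y_{ij}(m)$ is killed by $\xi^{k+1}$ for all vectors $\xi=(p_ip_j^*z^m)$, with $p,p^*,z$ arbitrary, if and only if it is a linear combination of products of at most $k$ minors of the Hankel matrix.
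\end{lemma}

\begin{proof}
The Hankel matrix of $\xi$ has rank at most one, so $\xi^2$ kills every minor. For the converse we may assume $1\le i,j\le n$, by adding variables and later setting them to zero. Number the rows by $\alpha=i+na$ and the columns by $\beta=j+nb$. A variable is then a class of pairs $(\alpha,\beta)$ modulo $(n,-n)$ which has a representative with positive entries. Give it the cost $(\alpha+\beta)^2$, and refine the cost to a monomial order.

Write $y\prec y'$ if there are representatives with $\alpha<\alpha'$ and $\beta<\beta'$. This is a strict partial order. Every chain is the diagonal of a minor, and by the rearrangement inequality it is the leading monomial of that minor.

The coefficient in $\xi^{k+1}$ of a monomial in $p,p^*,z$ is a differential operator. It is a positive combination of all monomials with given multisets of indices $i$ and $j$ and a given sum of the $m$. A cheapest of these monomials has no comparable factors, since exchanging $\beta$ and $\beta'$ would lower the cost.

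There is only one monomial without comparable factors in this operator. Indeed, all representatives of its factors can be listed as $(\alpha_t,\beta_t)_{t\in\Z}$ with $\alpha_t$ weakly increasing and $\beta_t$ weakly decreasing. The two multisets determine these sequences up to shifts of $t$, and the sum of the $m$ determines the relative shift.

Thus a product of $k+1$ pairwise incomparable variables, repetitions allowed, is the unique cheapest monomial of an operator which kills our polynomial. It therefore does not divide the leading monomial. By Dilworth's theorem the leading monomial is a product of at most $k$ chains. Subtract a multiple of the corresponding product of minors and use induction.
\end{proof}

Let $H_s=\C[z_1,\dots,z_s]\rtimes\mathfrak S_s$, with $\deg z_j=1$. We identify left and right modules by the anti-involution which fixes the $z_j$ and inverts permutations. For a partition $\mu$ of $s$ let $L_\mu$ be the Specht module, with $L_{(s)}$ trivial, and let $\Pi_\mu=H_s\otimes_{\mathfrak S_s}L_\mu$. Let $\Delta_\mu$ be the largest quotient of $\Pi_\mu$ whose $\mathfrak S_s$-constituents $L_\lambda$ all satisfy $\lambda\ge\mu$ in the dominance order. We use the following results of Kato \cite{Kat1,Kat2}.
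\begin{enumerate}
\item[(K1)] The graded Frobenius characteristic of $\Delta_\mu$ is $P'_\mu$.
\item[(K2)] $\Pi_\lambda$ has a finite filtration by shifts of the $\Delta_\mu$, $\mu\le\lambda$, with $\Delta_\lambda$ on top. The graded multiplicities are the Kostka polynomials $K_{\lambda\mu}(q)$.
\item[(K3)] $\Tor_i^{H_s}(\Delta_\mu,\Delta_\nu)=0$ for $i>0$.
\end{enumerate}
Statement (K3) is the dual form of the Ext-orthogonality between $\Delta_\mu$ and the dual of the total Springer representation by which $\Delta_\nu$ is filtered.

\begin{lemma}\label{delta}
{\rm(a)} $\Delta_\mu$ is isomorphic to the span $G_\mu$ of the polynomials
\[
\prod_r\det\bigl(v_{Ij}\,\zeta_I^{m_j}\bigr)_{1\le I\le\mu'_r,\ j\in D_r}
\]
in variables $v_{Ij},\zeta_I$, where $\{1,\dots,s\}=\bigsqcup D_r$, $|D_r|=\mu'_r$ and $m_j\ge0$. Here $\mathfrak S_s$ permutes the indices $j$, and $z_j$ acts by the substitution $v_{Ij}\mapsto\zeta_Iv_{Ij}$.

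{\rm(b)} The restriction of $\Delta_\mu$ to $H_{s-1}$ has a finite filtration whose quotients are direct sums of shifted modules $\Delta_\lambda$.
\end{lemma}

\begin{proof}
The module $G_\mu$ is generated by its degree zero part $L_\mu$, and it lies in a sum of copies of the permutation module of type $\mu$. So it is a quotient of $\Delta_\mu$.

We use induction on $s$. Filter $G_\mu$, as an $H_{s-1}$-module, by the largest $I$ for which $v_{Is}$ occurs. The $I$-th quotient is identified with the space of coefficients of $v_{Is}$. Suppose that removing a box from row $I$ of $\mu$ gives a partition $\lambda$. Placing $s$ in the column of that box shows that the $I$-th quotient contains $\C[\zeta_I]G_\lambda$.

Let $e$ be the number of indices $J$ with $\lambda_J=\lambda_I$, where $e=\infty$ if $\lambda_I=0$. The sum $\sum_{0\le t<e}\zeta_I^tG_\lambda$ is direct. This is clear if $\lambda_I=0$. Otherwise a permutation of these indices $J$ multiplies all elements of $G_\lambda$ by the same sign. So a relation $\sum\zeta_I^tg_t=0$ also holds with each $\zeta_J$ in place of $\zeta_I$, and all $g_t$ vanish.

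By induction, the Hilbert series of $G_\mu$ is therefore at least
\[
\sum_\lambda\frac{1-q^e}{1-q}\,\dim_q\Delta_\lambda\qquad(q^\infty=0).
\]
By (K1) and the branching rule $\partial P_\mu/\partial p_1=\sum_\lambda(1-q^e)P_\lambda$, where $p_1$ is the first power sum \cite[III.5]{M}, this is the Hilbert series of $\Delta_\mu$. Hence equality holds at every step, which proves (a) and (b).
\end{proof}

\begin{proposition}\label{upper}
$\ch S(\tilde\g_{<0})/J_k\le\chi_k$.
\end{proposition}

\begin{proof}
As coordinates on $\tilde\g_{<0}$ take the entries $S_{ij}(m)$, $C_i(m)$, $R_j(m)$ in positions $(i,j)$, $(i,n)$, $(n,j)$ of the coefficient of $t^{-m-1}$, where $i,j<n$. Give them the weights $q^{m+1}x_iy_j$, $q^{m+1}x_i$, $q^{m+1}y_j$. Characters for $\tilde\g$ are obtained by putting $y_j=x_j^{-1}$. The dual of $S(\tilde\g_{<0})/J_k$ is the space $\V$ of polynomials killed by $\xi^{k+1}$ for all $\xi=(p_ip_j^*z^m)$ with $\sum_{i=1}^np_ip_i^*=0$.

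Let $\V'$ be the space of polynomials which satisfy the condition of Lemma \ref{minors} in the variables $(S,C)$, with $R$ regarded as a parameter. Define $\V''$ in the same way for $(S,R)$. For a weight vector $\varphi\in\V$ let $\varphi^0$ be its component of highest degree in $R$. Given $p^*$ with $p_n^*\ne0$ and any $p_1,\dots,p_{n-1}$, we can satisfy the trace condition by the choice of $p_n$. This choice affects only the $R$-coordinates of $\xi$. Rescaling these coordinates and passing to the limit gives $\varphi^0\in\V'$. The weight of $\varphi$ fixes $\deg_C-\deg_R$, so $\varphi^0$ is also the component of highest degree in $C$, and $\varphi^0\in\V''$. Hence $\ch\V\le\ch(\V'\cap\V'')$.

Let $W=\C^{n-1}$. The polynomials of degrees $c,b,a$ in $S,C,R$ form the space $X\otimes_{H_c}Y$, where
\[
X=\bigl(W^{\otimes(c+b)}[z_1,\dots,z_{c+b}]\bigr)_{\mathfrak S_b},\qquad
Y=\bigl(W^{*\otimes(c+a)}[z_1,\dots,z_{c+a}]\bigr)_{\mathfrak S_a}.
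\]
The coinvariants are taken in the last $b$, respectively $a$, positions, and the exponent of $z_j$ records the index $m$. Both $X$ and $Y$ are projective over $H_c$.

Put $s=c+b$. Then $W^{\otimes s}[z]=\bigoplus_\lambda\mathbb S_\lambda(W)\otimes\Pi_\lambda$, where $\mathbb S_\lambda$ is the Schur functor. If $\mu_1\le k<\nu_1$, then $\operatorname{Ext}^1(\Delta_\mu,\Delta_\nu)=0$. Indeed, by (K2) the kernel of $\Pi_\mu\to\Delta_\mu$ is generated by constituents $L_\lambda$ with $\lambda_1\le k$, and $\Delta_\nu$ has none. So $W^{\otimes s}[z]$ has a submodule filtered by the $\Delta_\mu$ with $\mu_1\le k$, with quotient filtered by those with $\mu_1>k$. The multiplicity space of $\Delta_\mu$ has character $\sum_\lambda K_{\lambda\mu}(q)s_\lambda(x)$, which is $P'_\mu(x)$ times a polynomial in $q$ depending only on $\mu$. Let $X_k\subset X$ be the image of this submodule, and define $Y_k\subset Y$ likewise.

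A tensor which is alternating in each of at most $k$ sets partitioning the positions involves only constituents $L_\lambda$ with $\lambda_1\le k$. So it lies in the above submodule, as do its multiples by polynomials in $z$. The row indices of a product of at most $k$ minors form such a tensor. By Lemma \ref{minors}, in the given degrees,
\[
\V'\subset X_k\otimes_{H_c}Y,\qquad\V''\subset X\otimes_{H_c}Y_k.
\]
The $H_c$-modules $(\Delta_\mu)_{\mathfrak S_b}$ and $(\Delta_\nu)_{\mathfrak S_a}$ are direct summands of the restrictions of $\Delta_\mu$ and $\Delta_\nu$. By Lemma \ref{delta}(b), applied repeatedly, and by (K3), all higher Tor groups between them vanish. In particular $\Tor_1(X/X_k,Y/Y_k)=0$, so the map $X_k\otimes(Y/Y_k)\to X\otimes(Y/Y_k)$ is injective. Hence $\V'\cap\V''$ lies in the image of $X_k\otimes Y_k$.

By the same vanishing, the character of $X_k\otimes Y_k$ is additive over the two filtrations. Summing over $a,b,c$, we get
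\[
\ch(\V'\cap\V'')\le\sum_{\mu_1,\nu_1\le k}\kappa_{\mu\nu}(q)P'_\mu(x)P'_\nu(y),
\]
with series $\kappa_{\mu\nu}$ independent of $k$ and $n$. Without the bound on $\mu_1,\nu_1$, the right side equals the character of the whole polynomial ring,
\begin{equation}\label{all}
\prod_i\frac1{(qx_i;q)_\infty(qy_i;q)_\infty}\ \prod_{i,j}\frac1{(qx_iy_j;q)_\infty}.
\end{equation}
Warnaar's identity \cite[Theorem 1.1]{W} states that
\[
\sum_{\mu,\nu}q^{\sum_r\left(\binom{\mu'_r}2+\binom{\nu'_r}2-\mu'_r\nu'_r\right)}P_\mu(x)P_\nu(y)
=\prod_i\frac1{(1-x_i)(1-y_i)}\prod_{i,j}\frac{1-x_iy_j}{1-q^{-1}x_iy_j}.
\]
At the alphabets $\{x_iq^m\}_{m\ge1}$ and $\{y_jq^m\}_{m\ge1}$ its right side becomes \eqref{all}. Since $n$ is arbitrary, we may compare coefficients of $P'_\mu(x)P'_\nu(y)$. This shows that $\kappa_{\mu\nu}$ is the power of $q$ in \eqref{chi}.
\end{proof}

For the lower bound we restrict matrix coefficients to diagonals, following the method of \cite{FS}.

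\begin{proposition}\label{lower}
$\ch L(k\Lambda_0)\ge\chi_k$.
\end{proposition}

\begin{proof}
Take charged free fermions $\psi_i^r,\psi_i^{*r}$, $1\le i\le n$, $1\le r\le k$, of conformal weight $\frac12$. The traceless combinations of the currents $E_{ij}(\zeta)=\sum_r{:}\psi_i^r(\zeta)\psi_j^{*r}(\zeta){:}$ generate $L(k\Lambda_0)$ from the vacuum $\mathbf 1$ of the Fock space. For partitions $\mu,\nu$ consider the generating series
\[
\Omega_{\mu\nu}=\prod_I\Bigl(\sum_{i<n}v_{Ii}E_{in}(\zeta_I)\Bigr)^{\mu_I}\prod_J\Bigl(\sum_{j<n}v'_{Jj}E_{nj}(\zeta'_J)\Bigr)^{\nu_J}\mathbf 1
\]
of vectors in $L(k\Lambda_0)$.

Let $\mu_1,\nu_1\le k$. For each $r$ choose $\mu'_r$ creation operators of the fields $\psi^r_i$, $i<n$, and $\nu'_r$ creation operators of the fields $\psi_j^{*r}$, $j<n$. We label them by pairs $(i,m)$ and $(j,m)$, where $m\ge0$ is the power of $\zeta$. Put the pair $\psi_n^r,\psi_n^{*r}$ in its lowest state of charge $\nu'_r-\mu'_r$. Let $\theta$ be the functional which takes the coefficient of the resulting Fock monomial; we say that $\theta$ has type $(\mu,\nu)$. Its conformal weight is the sum of the chosen $m$ plus the exponent of $q$ in \eqref{chi}.

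Counting fermions with index less than $n$ shows that $\theta(\Omega_{\tilde\mu\tilde\nu})=0$ if $|\tilde\mu|<|\mu|$ or $|\tilde\nu|<|\nu|$. If both sizes agree, none of these fermions can be contracted. By Wick's theorem, $\theta(\Omega_{\tilde\mu\tilde\nu})$ is then, up to a common sign, a sum over all ways of assigning $\mu'_r$ currents of the first kind and $\nu'_r$ of the second kind to each $r$. The summand is
\[
\prod_r\det(v_{Ii}\zeta_I^m)\,\det(v'_{Jj}\zeta_J'^{\,m})\,
\frac{\prod(\zeta_I-\zeta_{I'})\prod(\zeta'_J-\zeta'_{J'})}{\prod(\zeta_I-\zeta'_J)},
\]
where the $r$-th factor involves the currents assigned to $r$. A summand vanishes if two currents with the same $I$, or the same $J$, are assigned to the same $r$. Hence the sum vanishes unless $\tilde\mu\le\mu$ and $\tilde\nu\le\nu$.

For $(\tilde\mu,\tilde\nu)=(\mu,\nu)$, the $r$-th factor must involve exactly the indices $I\le\mu'_r$ and $J\le\nu'_r$. So, up to a nonzero factor depending only on the type,
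\[
\theta(\Omega_{\mu\nu})=\pm\prod_r\det(v_{Ii}\zeta_I^m)_{I\le\mu'_r}\cdot\prod_r\det(v'_{Jj}\zeta_J'^{\,m})_{J\le\nu'_r}.
\]
The first products span $W^{\otimes|\mu|}\otimes_{\mathfrak S_{|\mu|}}G_\mu$, whose character is $P'_\mu(x)$ by Lemma \ref{delta}(a) and (K1). The second products span a space with character $P'_\nu(x^{-1})$.

For each type choose functionals $\theta$ whose values on $\Omega_{\mu\nu}$ form a basis of the tensor product of these two spaces. Together the chosen functionals have character $\chi_k$. Suppose their restrictions to $L(k\Lambda_0)$ satisfy a nontrivial linear relation. Among the types which occur in it take those with $|\mu|+|\nu|$ least, and among these a maximal one in the dominance order. Evaluation on $\Omega_{\mu\nu}$ kills all the other types, and we get a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
The algebra $S(\tilde\g_{<0})/J_k$ maps onto $\gr L(k\Lambda_0)$. By Propositions \ref{upper} and \ref{lower},
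\[
\chi_k\le\ch L(k\Lambda_0)\le\ch S(\tilde\g_{<0})/J_k\le\chi_k.\qedhere
\]
\end{proof}

\section*{Combinatorial identities}

Consider colored partitions in which parts not divisible by $3$ come in the colors $0,1,2$ and parts divisible by $3$ come in the colors $1,2$. Let $a_{i,m}$, $b_{i,m}$, $c_{i,m}$ be the multiplicities of the parts $3m+1$, $3m+2$, $3m$ of color $i$.

\begin{thmC}
Let $k_0,k_1,k_2$ be nonnegative integers with sum $k\ge1$, and let $M=k+3$. The generating function of the colored partitions satisfying \eqref{D1}, \eqref{D2} and \eqref{IC} is
\[
\frac{(q^3;q^3)_\infty\,(q^M;q^M)_\infty^2}{(q;q)_\infty^3}\ \prod_{i=0}^2(q^{k_i+1};q^M)_\infty\,(q^{M-k_i-1};q^M)_\infty.
\]
\end{thmC}

\begin{proof}
By Theorem A this generating function is the principally specialized character of $L(\Lambda)$. By Lepowsky's numerator formula (cf.\ \cite[Section 10.10]{K}), that character is $D(k_0+1,k_1+1,k_2+1)/D(1,1,1)$. Here, with $s=s_0+s_1+s_2$,
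\[
D(s_0,s_1,s_2)=(q^s;q^s)_\infty^2\prod_i(q^{s_i};q^s)_\infty(q^{s-s_i};q^s)_\infty
\]
is the specialization $e^{-\alpha_i}\mapsto q^{s_i}$ of the denominator of $A_2^{(1)}$.
\end{proof}

The case $(k_0,k_1,k_2)=(1,0,0)$ is the identity of \cite{MP2}. For $(1,1,1)$ the product equals $(-q;q)_\infty^3/(-q^3;q^3)_\infty$. So in that case the admissible partitions of an integer are equinumerous with its partitions into distinct colored parts.

\begin{remark}
For $n\ge4$ and $k\ge2$ we do not obtain explicit difference conditions. For vacuum modules, Theorem B reduces this problem to commutative algebra: the standard monomials of any Gr\"obner basis of $J_k$ give a PBW basis of $L(k\Lambda_0)$.
\end{remark}

\end{document}
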